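# Harmonic immersions in codimension zero: the non-vanishing Jacobian problem for arbitrary smooth coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every second-order elliptic equation with smooth real coefficients has, near any compact set in $\mathbb R^n$, $n$ solutions whose Jacobian determinant vanishes nowhere. In particular, every Riemannian metric on the closed $n$-ball admits a harmonic immersion into $\mathbb R^n$. The previous general bound was $2n$ solutions, and $n$ is optimal. The main tool is a construction of exponentially growing complex solutions without zeros for an arbitrary metric.

## 1. The problem and the result

Let
$$L=g^{ij}\partial_i\partial_j+v^i\partial_i+v^0$$
have smooth real coefficients, with $(g^{ij})$ symmetric and positive definite. Near each point there are $n$ solutions of $Lu=0$ with independent gradients. The non-vanishing Jacobian problem asks whether this can be achieved on a whole domain. For the Laplace–Beltrami operator it asks for a harmonic immersion into $\mathbb R^n$. For $\nabla\cdot\gamma\nabla$ it is a standard hypothesis in hybrid imaging; see [A, CD].

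### Previous results

- **Dimension two.** For the conductivity equation the answer is yes, by the extensions of the Radó–Kneser–Choquet theorem in [AN, BaMN].
- **Prescribed boundary data.** In dimension three no boundary data work for all conductivities [BrMN, C], even if one only wants to avoid critical points [ABD]. The data must depend on the coefficients.
- **Isotropic conductivities.** The complex geometrical optics (CGO) solutions of [SU] give gradients of full rank using $n$ solutions for even $n$, and $n+1$ solutions for odd $n$ [BBMT, MB]. Generic metrics do not admit the limiting Carleman weights on which CGO constructions rest [LS].
- **General coefficients.** The best bound I know is $2n$. Greene and Wu [GW] obtain harmonic immersions into $\mathbb R^{2n}$. Alberti and Capdeboscq [AC] show that an open dense set of $2n$-tuples of solutions has full rank. See [CD] for piecewise regular coefficients and [A] for random data.

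### What is new

**Theorem.** *Let $n\ge3$, let $K\subset\mathbb R^n$ be compact, and let $L$ be as above near $K$. There are real solutions $u_1,\dots,u_n$ of $Lu=0$ near $K$ such that*
$$\det(\nabla u_1,\dots,\nabla u_n)>0\quad\text{on }K.$$

**Corollary.** *Let $X\subset\mathbb R^n$, $n\ge3$, be a bounded smooth domain.*

1. *Every smooth Riemannian metric on $\overline X$ admits a harmonic immersion $\overline X\to\mathbb R^n$. In particular, it admits a harmonic function without critical points.*
2. *For every smooth anisotropic conductivity $\gamma$ on $\overline X$, there are $n$ smooth Dirichlet data whose solutions have positive Jacobian on $\overline X$. The same data work for all conductivities sufficiently $C^{0,\alpha}$-close to $\gamma$.*

The corollary follows by extending the coefficients and applying the theorem; its last sentence follows from Schauder estimates.

To my knowledge the theorem is new even for isotropic conductivities in dimension three. For general anisotropic coefficients I know of no earlier construction of even one solution without critical points. The maps we construct are local diffeomorphisms; we do not claim that they are injective or generic.

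### The idea

Bal, Guo and Monard [BGM] study the reconstruction of a conductivity from current densities. They treat rank conditions on solutions as open, diffeomorphism-invariant conditions, to be verified on model solutions. For isotropic media they obtain two globally independent gradients from the real and imaginary parts of *one* exponentially growing solution [BGM, Propositions 2.5, 2.11, 2.13].

We also use real and imaginary parts of exponentially growing solutions, but for every metric. A single complex phase is no longer available, so we add Gaussian modes concentrated on closely spaced hypersurfaces. Consecutive modes are reflections of each other. They are in phase exactly where their moduli agree, so their sum has no zeros. The use of rapid zigzags is inspired by the convex integration of Nash, Kuiper and Gromov.

### Conventions and quoted results

The symbols $\nabla$, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ refer to the metric $g$, and the inner product is extended complex bilinearly. We write $f\perp h$ if $\langle df,dh\rangle\equiv0$. A *chart* is a diffeomorphism from a neighbourhood of $K$ onto an open subset of $\mathbb R^n$.

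We may alter $L$ away from $K$. Extending $L$, we assume that $K$ is a closed ball. It then suffices to make the determinant nonzero.

Besides Borel's lemma and interior elliptic estimates, we use two classical facts.

**(T)** If a real vector field $T$ satisfies $Ty=1$ near a compact set, for some function $y$, then $Tf=h$ has a smooth solution on that set for every smooth $h$ [DH, Theorem 6.4.1].

**(C)** Suppose $d\psi\ne0$ on the closure of a bounded open set $\Omega$, and let $\varphi=e^{\lambda\psi}$ with $\lambda$ sufficiently large. For small $\varepsilon>0$,
$$\|e^{\varphi/\varepsilon}f\|_{L^2}\le C\varepsilon^{3/2}\|e^{\varphi/\varepsilon}L^*f\|_{L^2},\qquad f\in C_c^\infty(\Omega).$$
This is Hörmander's Carleman estimate [H, §§8.3, 8.6]. By Hahn–Banach, $Lu=F$ then has a solution in $\Omega$ with $\|e^{-\varphi/\varepsilon}u\|_{L^2}\le C\|e^{-\varphi/\varepsilon}F\|_{L^2}$.

## 2. Two geometric lemmas

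**Lemma 1.** *If $f$ is the first coordinate of a chart, there is a chart $(f,x_1,\dots,x_{n-1})$ with every $x_j\perp f$.*

*Proof.* Work in the given chart. Extend $\nabla f/|\nabla f|^2$ from a neighbourhood of $K$ to a vector field on $\mathbb R^n$ that has first component $1$ and equals $\partial_1$ outside a compact set. Let the $x_j$ be the coordinates of the point where the orbit meets $\{f=0\}$. ∎

**Lemma 2.** *Let $p_1,p_2$ be two coordinates of a chart, and let $\delta>0$. There are functions $\psi,\theta$ near $K$ with independent differentials such that:*

- *$\psi$ is a function of $(p_1,p_2)$, and $\theta\perp\psi$;*
- *on $K$, $\operatorname{span}(d\psi,d\theta)$ is within angle $\delta$ of $\operatorname{span}(dp_1,dp_2)$.*

*Proof.* Work in the chart, scaled so that $|p_1|<1$ on $K$. Extend $g$ to be Euclidean outside a compact set.

Let $F$ be a smooth periodic triangular wave with rounded corners. Its only critical points are nondegenerate extrema with values $\pm4$. We require $F''\le0$ where $F\ge-3$, and $F''\ge0$ where $F\le3$. For large $\Lambda$ put
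$$\psi=p_1+F(\Lambda p_2),\qquad m=\Lambda F'(\Lambda p_2),\qquad \mathbf n=\nabla\psi/|\nabla\psi|.$$
Since $|\nabla\psi|\asymp1+|m|$, each orbit of $\mathbf n$ meets $\{\psi=0\}$ exactly once. Let $\theta$ be the value of $p_2$ at that point. Then $\theta\perp\psi$ and $d\psi\wedge d\theta\ne0$.

Fix $z\in K$ with $\psi(z)\ge0$; the other case follows by changing the signs of $p_1$ and $F$. Consider the orbit segment from $\{\psi=0\}$ to $z$.

Where $|m|\ge\Lambda^{1/2}$, the derivative $\mathbf np_2$ has the sign of $m$ and is bounded away from zero. An orbit starting in $\{F\ge-3\}$ therefore stays there, enters
$$\mathcal C=\{F>3,\ |m|\le\Lambda^{1/2}\}$$
within length $O(1/\Lambda)$, and remains in $\mathcal C$.

Our segment lies in $\{F\ge-3\}$. Otherwise, since $F>-1$ at $z$, it would pass through a point with $F=-3$, and hence $p_1\ge3$. From there until it enters $\mathcal C$ we have $p_1\ge3-o(1)$. Afterwards $p_1\ge\psi-4\ge2-o(1)$. Either alternative contradicts $p_1(z)<1$.

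Let $\mathcal V=\ker dp_1\cap\ker dp_2$. The common kernel of $d\psi,d\theta$ at $z$ is the image of $\mathcal V$, taken at the initial point, under the flow of $\nabla\psi/|\nabla\psi|^2$. Write a transported vector as $J=\mu e+\xi$, where $\xi\in\mathcal V$ and $e$ is a unit vector orthogonal to $\mathcal V$ and $\mathbf n$. For $v$ orthogonal to $\mathbf n$,
$$\langle\nabla_{\mathbf n}J,v\rangle=\frac{\operatorname{Hess}\psi(J,v)}{|\nabla\psi|},\qquad \operatorname{Hess}\psi=\Lambda^2F''\,dp_2^2+O(1+|m|).$$
Also $\langle\nabla_{\mathbf n}e,\xi\rangle=O(|\xi|)$, because $\mathcal V$ is a fixed smooth distribution orthogonal to $e$. Differentiating with respect to arclength gives
$$\mu'=\kappa\mu+O(|J|),\qquad |\xi|'=O(|J|),\qquad \kappa=\frac{\Lambda^2F''\,dp_2(e)^2}{|\nabla\psi|}.$$
We have $\kappa\le0$ on the segment. Since $|dp_2(e)|\asymp(1+|m|)^{-1}$, we have $\kappa\le-c\Lambda^{1/2}$ in $\mathcal C$.

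The ratio $f=|\mu|/|\xi|$ starts at zero and satisfies $f'\le\kappa f+C$ while $f\le1$. Hence $f=O(\Lambda^{-1/2})$ throughout. The two kernels are therefore close, and so are their annihilators. ∎

## 3. Exponential solutions without zeros

**Proposition 3.** *Let $\psi,\theta,y$ be real functions with independent differentials near a compact set $\Pi$. Suppose $\theta\perp\psi$ and $y\perp\psi$. For every $\delta>0$ there is a nowhere vanishing complex solution $U$ of $LU=0$ near $\Pi$ such that*
$$\operatorname{span}(d\operatorname{Re}U,\ d\operatorname{Im}U,\ dy)$$
*is three-dimensional and within angle $\delta$ of $\operatorname{span}(d\psi,d\theta,dy)$ on $\Pi$.*

We work on a compact neighbourhood of $\Pi$, shrunk finitely many times. We choose large constants $\lambda$, $M$, $A$, in that order, and then let $w\to0^+$, with
$$\ell=A\log(1/w),\qquad \varepsilon=w^2/\ell.$$
Unless stated otherwise, constants may depend on $\lambda,M,A$ but not on $w$. Put
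$$\varphi=e^{\lambda\psi},\qquad \vartheta=M\theta,\qquad T=\frac{\nabla y}{|\nabla y|^2},\qquad V=\frac{\nabla\psi}{|\nabla\psi||\nabla y|},$$
$$H=\frac{|\nabla\varphi|}{|\nabla y|},\qquad B=VH,\qquad \eta=\frac{T\vartheta}{2H}.$$
By hypothesis, $T\varphi=V\vartheta=0$. With $H_0=|\nabla\psi|/|\nabla y|$ we have
$$H=\lambda\varphi H_0,\qquad B=\lambda\varphi(\lambda H_0^2+VH_0).$$
For large $\lambda$, therefore, (C) holds and
$$B>0,\qquad H^2/B\le2\varphi. \tag{1}$$

### Step 1. Two matching phases

We seek formal series $\Phi^\pm(z;\tau,w,\varepsilon)$ in three independent variables $\tau,w,\varepsilon$, with coefficients smooth in $z$. Give these variables degrees $1,1,2$, and let a subscript $j$ denote the part of degree $j$. Set $D_i=\partial_i+(\partial_iy)\partial_\tau$ and
$$E(\Phi)=g^{ij}D_i\Phi D_j\Phi+\varepsilon(g^{ij}D_iD_j\Phi+v^iD_i\Phi)+\varepsilon^2v^0.$$
After substituting $\tau=y-\text{const}$, we have $Le^{\Phi/\varepsilon}=\varepsilon^{-2}E(\Phi)e^{\Phi/\varepsilon}$. We require $E(\Phi^\pm)=0$ and
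$$\mathcal M^\pm:=\Phi^\pm\big|_{\tau=w/2\pm w^2\eta}-\Phi^\mp\big|_{\tau=-w/2\pm w^2\eta}=0. \tag{2}$$

Start with
$$\Phi_0^\pm=\varphi,\qquad \Phi_1^\pm=\pm iH\tau+iw\vartheta.$$
Then $E$ vanishes in degree zero. Since
$$\langle d\varphi\pm iH\,dy,df\rangle=\pm iH|\nabla y|^2(T\mp iV)f,$$
the equation $E=0$ in degree $j\ge1$ reads
$$\partial_\tau\Phi^\pm_{j+1}=-(T\mp iV)\Phi_j^\pm+\mathcal R_j^\pm. \tag{3}$$
Here $\mathcal R_1^\pm=0$, and $\mathcal R_j^\pm$ is determined by $\Phi_0^\pm,\dots,\Phi_{j-1}^\pm$ and $\partial_\tau\Phi_j^\pm$. For $j=1$ take
$$\Phi_2^\pm=-\tfrac12\tau^2(B\pm iTH)-iw\tau T\vartheta\pm\tfrac i8w^2TH+f_2, \tag{4}$$
where $f_2(z;w,\varepsilon)$ has degree two and is common to both signs. Then (2) holds in degrees zero and one. In degree two,
$$\mathcal M_2^\pm=iw^2(2H\eta-T\vartheta)=0.$$

Now suppose that $j\ge2$, that $E$ vanishes through degree $j-1$, and that (2) holds through degree $j$. Define $\Phi^\pm_{j+1}$ by (3), with value zero at $\tau=0$.

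The sum $\mathcal M^++\mathcal M^-$ vanishes when $w=0$. So its part of degree $j+1$ equals $2wh$, where $h$ is a polynomial in $(w,\varepsilon)$ of degree $j$. Solve $Tf=h$ coefficientwise by (T), and add $f$ to both $\Phi_j^+$ and $\Phi_j^-$.

This preserves the conditions already obtained. It changes $\Phi_{j+1}^\pm$ by $-\tau(T\mp iV)f$, and hence changes each of $\mathcal M_{j+1}^\pm$ by $-wTf$. Their sum is now zero. Subtracting $\frac12\mathcal M_{j+1}^\pm$ from $\Phi_{j+1}^\pm$ makes both zero and completes the induction.

By Borel's lemma, realize $\Phi^\pm$ as smooth functions. Then $E(\Phi^\pm)$ and $\mathcal M^\pm$ vanish to infinite order at $\tau=w=\varepsilon=0$.

### Step 2. An exact solution

For $k\in\mathbb Z$ let
$$\tau_k=y-kw,\qquad \Psi_k(z)=\Phi^\pm(z;\tau_k,w,\varepsilon).$$
**From now on $\pm$ means $(-1)^k$.** Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
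$$U^0=\sum_k\chi\Big(\frac{\tau_k}{w\ell}\Big)e^{\Psi_k/\varepsilon}.$$
On the support of the $k$th term, (4) gives
$$|e^{\Psi_k/\varepsilon}|=e^{(\varphi+\operatorname{Re}f_2)/\varepsilon}\exp\Big(-\frac{B\tau_k^2}{2\varepsilon}+o(1)\Big). \tag{5}$$
The factor $e^{\operatorname{Re}f_2/\varepsilon}$ is independent of $k$ and lies between $w^C$ and $w^{-C}$. Where the cutoff varies, the last factor is $O(e^{-c\ell^3})$. Thus $LU^0$ and each of its derivatives are $e^{\varphi/\varepsilon}O(w^\infty)$.

By (C) there is a solution $U$ of $LU=0$ with $\|e^{-\varphi/\varepsilon}(U-U^0)\|_{L^2}=O(w^\infty)$. The weight varies by a bounded factor on balls of radius $\varepsilon$. Interior estimates on these balls show that $U-U^0$ and each of its derivatives are $e^{\varphi/\varepsilon}O(w^\infty)$ pointwise.

### Step 3. The solution in one slab

Consider the slab $kw\le y\le(k+1)w$. All estimates below are uniform in $k$. One of $|\tau_k|,|\tau_{k+1}|$ is at most $w/2$, while every other $|\tau_j|$ is at least $w$. Choose $A$ with $\frac38A\min B\ge50$. By (5), the other modes together are $O(w^{50})$ relative to the larger of modes $k$ and $k+1$. Each differentiation costs at most $O(\varepsilon^{-1})$.

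Set
$$s=y-(k+\tfrac12)w\mp w^2\eta.$$
Let $O_j$ denote a smooth function of $(z,s,w,\varepsilon)$, evaluated at $s=s(z)$, whose Taylor terms in $(s,w,\varepsilon)$ have degree at least $j$. Here $s$ has degree one. Such a function is $O(w^j)$. Its derivative along a bounded vector $v$ is $O(w^{j-1})$, and is $O(w^j)$ if $dy(v)=O(w)$.

By (2) and (4),
$$P:=\tfrac12(\Psi_k+\Psi_{k+1})=\varphi+iw\vartheta_\pm+O_2,\qquad \vartheta_\pm:=\vartheta\pm H/2, \tag{6}$$
and $\frac12(\Psi_{k+1}-\Psi_k)=sq+O(w^\infty)$, where
$$\operatorname{Re}q=\tfrac12wB+O_2,\qquad \mp\operatorname{Im}q=H+O_1.$$
Define
$$t=\mp s\operatorname{Im}q,\qquad r=\frac{\operatorname{Re}q}{\mp\operatorname{Im}q}=\frac{wB}{2H}+O_2,\qquad b=\frac t\varepsilon,\qquad a=rb.$$
Then $Q:=sq/\varepsilon=a\mp ib$, with $r\asymp w$ and $|a|\le C\ell$.

We have $|\cosh Q|^2=\sinh^2a+\cos^2b$ and $|\sinh Q|\le\cosh a$. If $|b|\le1$, then $|\cosh Q|\ge\frac12\cosh a$. If $|b|\ge1$, then $|a|\ge r$. In both cases, for small $w$,
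$$|\cosh Q|\ge\tanh r\,\cosh a\ge cw\cosh a.$$
Consequently
$$U=2e^{P/\varepsilon}\cosh Q\,\big(1+O(w^{20})\big), \tag{7}$$
with the error estimated in $C^2$. **In particular, $U$ has no zeros.**

The same inequalities give $|\tanh Q|\le\coth r$ and $|\tanh Q|\le\coth|a|\le1+1/|a|$. Since $|s|\le w/2+O(w^2)$ and $|s/a|=O(w/\ell)$, for small $w$ we obtain
$$|\tanh Q|\le\frac{3H}{wB},\qquad |s\tanh Q|\le w,\qquad |a\tanh Q|\le C\ell. \tag{8}$$

### Step 4. The differential

Write $U=e^{R+iS}$ locally. The forms $dR,dS$ span the same space as $d\operatorname{Re}U,d\operatorname{Im}U$. By (7),
$$\varepsilon(dR+i\,dS)=dP+\tanh Q\,(q\,ds+s\,dq)+O(w^{20}). \tag{9}$$
On $\ker dy$ we have $q\,ds=iw^2H\,d\eta+O(w^3)$ and $dq=\mp i\,dH+O(w)$. By (6) and (8), the restriction of (9) to $\ker dy$ is
$$d\varphi+iw\Big(M\,d\theta+c_1\,dH+c_2\frac{H^2}{B}\,d\eta\Big)+O(w^2),$$
with complex coefficients $|c_1|\le2$ and $|c_2|\le3$. Hence, on $\ker dy$,
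$$\varepsilon\,dR=d\varphi+O(w),\qquad \frac{\varepsilon}{wM}\,dS=d\theta+\omega, \tag{10}$$
where $\omega$ stays bounded as $w\to0$.

On $\ker d\psi$ we have $d\eta=\frac{M}{\lambda\varphi}\,d\big(\frac{T\theta}{2H_0}\big)$. So (1) gives
$$|\omega|\le\frac{C_0}{\lambda}+\frac{C_\lambda}{M}+O(w)\qquad\text{on }\ker dy\cap\ker d\psi. \tag{11}$$
Here $C_0$ is independent of all four parameters, and $C_\lambda$ depends only on $\lambda$ among them.

Choose $\lambda$, then $M$, to make the first two terms small. Modulo $dy$, the direction of $dR$ tends to that of $d\psi$. The normalized $dS$ is $d\theta$, plus a bounded multiple of $d\psi$, plus a small form. This proves Proposition 3. ∎

## 4. Proof of the theorem in odd dimensions

Proposition 3 controls $dU$ only modulo $dy$. That is enough if $dy$ already lies in the span of the differentials of known solutions.

**Lemma 4.** *Let $(y,x_1,\dots,x_{n-1})$ be a chart with every $x_j\perp y$. Let $u_1,\dots,u_m$ be real solutions near $K$, with $n-m$ even. Suppose that on $K$*
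$$dy\in\operatorname{span}(du_1,\dots,du_m),\qquad du_1\wedge\dots\wedge du_m\wedge dx_1\wedge\dots\wedge dx_{n-m}\ne0.$$
*Then the theorem holds.*

*Proof.* For $1\le j\le(n-m)/2$, apply Lemma 2 to $(x_{2j-1},x_{2j})$ to obtain $\psi_j,\theta_j$. Since $\psi_j$ is a function of this pair, $\psi_j\perp y$. For small $\delta$, the forms $d\psi_j,d\theta_j,dy$ are independent.

Proposition 3 now gives a solution $U_j$ for which $\operatorname{span}(d\operatorname{Re}U_j,d\operatorname{Im}U_j,dy)$ is arbitrarily close to $\operatorname{span}(dx_{2j-1},dx_{2j},dy)$ on $K$.

Spanning is an open condition and $K$ is compact. Thus these spaces, together with the $du_i$, span every cotangent space. The form $dy$ is redundant. So the $n$ solutions $u_i,\operatorname{Re}U_j,\operatorname{Im}U_j$ have independent differentials. ∎

### The first solution

For any $n\ge3$, Lemma 1 gives a chart $(\psi,\theta,y,z')$, with $z'\in\mathbb R^{n-3}$, in which every other coordinate is $\perp\psi$. Work in this chart.

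Extend $L$ to $\mathbb R^n$ by patching it with the Euclidean Laplacian. This preserves the orthogonality relations. Choose $\rho$ so that the open cube $(-\rho,\rho)^n$ contains $K$, and so that $g$ is Euclidean outside a compact subset of this cube.

Apply Section 3 on $\Pi=[-\rho-2,\rho+2]^n$. We obtain $U=e^{R+iS}$, with $S$ single-valued. By (10) and (11), the Jacobian matrix of $(\varepsilon R,\varepsilon S/(wM))$ with respect to $(\psi,\theta)$ has the form
$$\begin{pmatrix}\ge c&O(w)\\ O(1)&\ge\frac12\end{pmatrix}. \tag{12}$$
Its average along any segment has the same form and is invertible. Hence $(R,S,y,z')$ is an injective local diffeomorphism on $\Pi$.

### Odd $n$

Consider the local diffeomorphism
$$\big(\operatorname{Re}U,\ \operatorname{Im}U,\ y+(\rho+2)S,\ z'\big).$$
If two points of $\Pi$ have the same image, their values of $R$ agree and their values of $S$ differ by $2\pi j$ for an integer $j$. The third coordinate forces $j=0$, and then the points coincide.

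Thus the solution $\operatorname{Re}U$ is the first coordinate of a chart. Apply Lemma 1 to it, and then Lemma 4 with $m=1$ and with $\operatorname{Re}U$ in the roles of both $u_1$ and $y$. This proves the theorem for odd $n$, including $n=3$. ∎

## 5. Even dimensions

We keep the first solution $U=e^{R+iS}$ of Section 4.

**Lemma 5.** *If $M$ is sufficiently large and $w$ is then sufficiently small, there is a chart $(S,x_1,\dots,x_{n-1})$ with every $x_j\perp S$ and*
$$dR\wedge dS\wedge dx_1\wedge\dots\wedge dx_{n-2}\ne0\quad\text{on }K.$$

Given this, apply Lemma 4 with $m=2$, $u_1+iu_2=U$, and $S$ in the role of $y$. That proves the theorem for even $n$. It remains to prove Lemma 5, which we do by following the gradient flow of $S$.

### Step 1. The full gradients

Work in slab $k$. Let $\nabla'$ denote the gradient along the level sets of $y$, and put $Z=\nabla'\vartheta_\pm$. Then
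$$Z/M\to\nabla'\theta\ \text{ in }C^1\text{ as }M\to\infty,\qquad d\varphi(Z)\text{ is independent of }M. \tag{13}$$

By (4), $T\Psi_k=\pm iH-B\tau_k+O_2$. Hence $T\operatorname{Im}P=O_2$, and
$$\nabla\operatorname{Im}P=wZ+O_2,\qquad \nabla t=H\nabla y+O_1,\qquad \nabla r=O_1.$$
Define
$$\Xi=\cosh2a+\cos2b,\qquad N=\sinh2a+r\sin2b,$$
$$\alpha=\frac{r\sinh2a-\sin2b}{\Xi},\qquad \beta=\frac N\Xi.$$
We have $\varepsilon Q=(r\mp i)t$ and $\tanh Q=(\sinh2a\mp i\sin2b)/\Xi$. So (7) gives
$$\varepsilon\nabla S=\nabla\operatorname{Im}P\mp\beta\nabla t\mp\frac{t\sin2b}{\Xi}\nabla r+O(w^{20}), \tag{14}$$
with the error estimated in $C^1$. Using (8) in both the real and imaginary parts,
$$\varepsilon\nabla R=\nabla\varphi+\alpha\nabla t+O(w),\qquad \varepsilon\nabla S=wZ\mp\beta\nabla t+O(w^2). \tag{15}$$

For $x\ge0$ we have $\sin x\ge-x/2$ and $|\sin x|\le\frac12(x+\sin x)$. It follows that $N$ has the sign of $b$, that $|N|\ge r|2b+\sin2b|$, and that
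$$|N|\ge\tfrac12|\sinh2a|,\qquad |\alpha|\le\Big(\frac1{2r}+2r\Big)|\beta|. \tag{16}$$

### Step 2. The flow in a slab

Use the coordinates $\zeta=(\psi,\theta,z')$ and $t$ on the slab. Put $W=\pm\varepsilon\nabla S/w$. Call $\{|b|\le\frac12\}$ the *core*.

**Outside the core,** (16) gives $|N|\ge cw\cosh2a$. Dividing (14) by $\beta$ yields
$$\varepsilon\nabla S/\beta=\mp\nabla t+Y,\qquad |Y|\le C,\qquad dt(Y)=O(w).$$
When we differentiate in $\zeta$ at fixed $t$, the quantity $b$ is constant and $\partial_\zeta a=O(|a|)$. Hence
$$\partial_\zeta\Xi=O(\ell)\cosh2a,\qquad \partial_\zeta N=O(\ell)|N|,\qquad \partial_\zeta Y=O(\ell).$$
Thus $|t|$ decreases along $W$, and the orbits solve
$$\frac{d\zeta}{dt}=G(\zeta,t),\qquad |G|\le C,\qquad |\partial_\zeta G|\le C\ell, \tag{17}$$
over $t$-intervals of length $O(w)$.

**In the core,** $\beta=r\,h(b)+O(w^3)$, where $h(b)=\tan b+b\sec^2b$. Note that $h(0)=0$ and $h'\ge2$. By (14), the flow of $W$ is
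$$\dot\zeta=\pm Z(\zeta)+h(b)G_1(\zeta)+O(w),\qquad \varepsilon\dot b=-G_2(\zeta)h(b)+O(w). \tag{18}$$
The coefficients are evaluated at $y=(k+\frac12)w$ and have bounded derivatives, and $G_2=\frac12BH|\nabla y|^2\ge c$. The errors are $O(w)$ in $C^1$ with respect to $(\zeta,b)$.

So the core is forward invariant. After time $\sigma$ in it,
$$|b|\le Ce^{-c\sigma/\varepsilon}+Cw. \tag{19}$$
On bounded time intervals $\int|b|=O(w)$, and $\zeta$ follows an orbit of $\pm Z$ up to $O(w)$.

A solution $(\xi,\nu)$ of the linearization of (18) satisfies
$$\dot\xi=\pm(\partial_\zeta Z)\xi+O(|b|+w)\xi+O(1)\nu,$$
$$\varepsilon\dot\nu=-(G_2h'+O(w))\nu+O(|b|+w)\xi.$$
Suppose initially $\xi=O(1)$ and $\nu=O(\ell)$. The second equation gives
$$\int|\nu|\le C\varepsilon\ell+C\int(|b|+w)|\xi|.$$
By Gronwall's inequality, on bounded time intervals
$$\xi=\xi_0+O(w),\qquad \nu=O(\ell), \tag{20}$$
where $\xi_0$ is the initial value of $\xi$ transported by the flow of $\pm Z$.

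### Step 3. A global cross-section

In the $(\theta,y)$-plane take the square wave formed by the segments
$$\{y=kw,\ |\theta|\le\rho+1\},\qquad \{\theta=\mp(\rho+1),\ kw\le y\le(k+1)w\}.$$
Its product with the $(\psi,z')$-space separates $\Pi$ into two sides.

On $y=kw$, (15) gives $\varepsilon\nabla S=(-1)^kH\nabla y+o(1)$. On $|\theta|=\rho+1$ the metric is Euclidean, and $\partial_\theta S>0$ by (12). So $\nabla S$ crosses every face towards the same side. Round the corners of the square wave slightly, preserving this property, and call the resulting product hypersurface $\Gamma$. An orbit segment in $\Pi$ meets $\Gamma$ at most once.

Every point of $(-\rho,\rho)^n$ is reached from $\Gamma$ by a forward $W$-orbit lying in its own slab and in the interior of $\Pi$. To see this, follow the orbit backwards. While in the core it is close to an orbit of $\mp\nabla'\theta$, by (13) and (18). Along the latter, $\theta$ moves towards $\mp(\rho+1)$ at a speed bounded below, and the other coordinates stay in $(-\rho,\rho)$. So our orbit meets $\Gamma$ or leaves the core in bounded time. In the second case it meets $\Gamma$ within a further length $O(w)$, by (17).

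Let $\pi(z)$ be the crossing point. By transversality, $\pi$ is a smooth submersion. As coordinates on $\Gamma$ take, in order, arclength along the rounded square wave, $z'$, and $\psi$. Their compositions with $\pi$ define $x_1,\dots,x_{n-1}$.

Each $x_j\perp S$. Since $S$ is strictly monotone on orbits, $(S,x_1,\dots,x_{n-1})$ is a chart.

The common kernel of $dx_1,\dots,dx_{n-2}$ is spanned by $\nabla S$ and any vector $J$ with $d\pi(J)=\partial_\psi$. It therefore suffices to prove that
$$\Delta:=\varepsilon\,dR(J)\,|\varepsilon\nabla S|^2-\varepsilon\,dS(J)\,\langle\varepsilon\nabla R,\varepsilon\nabla S\rangle>0.$$

### Step 4. Positivity of $\Delta$

Construct $J$ by moving the initial point on $\Gamma$ in the direction $\partial_\psi$. Parametrize the orbits by $t$ outside the core and by time inside it. Write $\xi=d\zeta(J)$ and $\nu=db(J)$.

At the initial point, $\partial_\psi t=O(w^2+|s|)$. If that point is outside the core, (17) gives $\xi=\partial_\psi+O(w\ell)$ and $\nu=0$ until the orbit enters the core. If it is in the core, then initially $\xi=\partial_\psi$ and $\nu=O(w^2/\varepsilon)=O(\ell)$. In either case (20) applies in the core.

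It follows that $J$ is bounded and $dy(J)=O(w)$. Moreover,
$$dQ(J)=(r\mp i)\nu+O(|a|).$$
The term $\nu$ occurs only in the core, where $|\tanh Q|\le2$. Together with (8), this gives $\varepsilon\tanh Q\,dQ(J)=O(\varepsilon\ell)=O(w^2)$. By (6) and (9),
$$\varepsilon\,dR(J)=d\varphi(\xi)+O(w),\qquad \varepsilon\,dS(J)=w\,d\vartheta_\pm(\xi)+O(w^2). \tag{21}$$

**Case 1: the orbit has spent time at most $\sqrt\varepsilon$ in the core.** Then $\xi=\partial_\psi+o(1)$. Write $\varphi'=\partial_\psi\varphi>0$. By (21),
$$\varepsilon\,dR(J)=\varphi'+o(1),\qquad \varepsilon\,dS(J)=\pm\tfrac12w\,\partial_\psi H+o(w).$$
By (15) and (16),
$$|\varepsilon\nabla S|^2=(1+o(1))\big(w^2|Z|^2+\beta^2|\nabla t|^2\big),$$
$$\langle\varepsilon\nabla R,\varepsilon\nabla S\rangle=w\,d\varphi(Z)\mp\alpha\beta|\nabla t|^2+O(w^2+w|\beta|).$$

In our coordinates $V=H_0\partial_\psi$. So $\partial_\psi H=B/H_0>0$ and $r=w\,\partial_\psi H/(2\varphi')+O(w^2)$. Thus (16) gives
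$$|\varepsilon\,dS(J)|\,|\alpha\beta|\le\big(\tfrac12\varphi'+o(1)\big)\beta^2.$$
Combining these estimates,
$$\Delta\ge w^2\Big(\varphi'|Z|^2-\tfrac12\,\partial_\psi H\,|d\varphi(Z)|\Big)+\tfrac12\varphi'\beta^2|\nabla t|^2-o(w^2+\beta^2).$$
By (13), the first bracket is uniformly positive for large $M$. Hence $\Delta>0$ for small $w$.

**Case 2: the orbit has spent longer in the core.** By (19), $b=O(w)$, so $\alpha=O(w)$ and $\beta=O(w^2)$. Equations (15), (20) and (21) give
$$\Delta/w^2=d\varphi(\xi_0)|Z|^2-d\vartheta_\pm(\xi_0)\,d\varphi(Z)+o(1),$$
where $\xi_0$ is the transport of $\partial_\psi$ by the flow of $\pm Z$.

Equivalently, $\xi_0$ is its transport by $\pm Z/M$, for a time bounded independently of $M$. The limiting field $\pm\nabla'\theta$ preserves $\psi$, because $\theta\perp\psi$ and $y\perp\psi$. For large $M$, therefore, $d\psi(\xi_0)\ge\frac12$, and $|\xi_0|$ is bounded independently of $M$. By (13),
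$$\Delta/w^2\ge cM^2-CM-o(1),$$
with $c,C>0$ independent of $M$. This is positive for large $M$ and then small $w$.

This proves Lemma 5 and completes the proof of the theorem. ∎
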